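\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Collinear quadruples and perfectoid approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The perfectoid approach to the weight-monodromy conjecture replaces a $p$-adic variety with a nearby variety of characteristic $p$. In doing so one is free to choose the embedding, the ambient space and its perfectoid cover. One may also pass to any variety dominating the given one.

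We show that this freedom is not enough. For every prime $p$, no variety that maps onto the surface of collinear quadruples of the Klein quartic can be approximated in characteristic $p$. In particular, this surface is not dominated by any set-theoretic complete intersection in a smooth projective toric variety.
\end{abstract}

\maketitle

\section{Approximable varieties}

We begin with a notion of approximation that is not tied to a particular ambient space. Our references for adic and perfectoid spaces are \cite{Hu96} and \cite{Sch12}. The main result is Theorem \ref{thm:main}.

Throughout the paper $\ell\ne p$ are primes and $C$ is a complete algebraically closed extension of $\Q_p$. Its tilt is $C^\flat$, the maximal ideal of its valuation ring is $\mathfrak m$, and its residue field is $k$. Varieties are irreducible, and we identify them with their adic spaces. We put $H^*(Z)=\Q\otimes\varprojlim_r H^*(Z_{\text{\'et}},\Z/\ell^r)$ and suppress Tate twists.

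\subsection{Towers and untilts}
Let $Y$ be a projective variety over $C^\flat$. A {\em tower} over $Y$ is a torsor under a pro-$p$ group $\Delta$, which may be trivial. Thus it is an inverse system of finite \'etale covers $Y'\to Y$, called the {\em levels} of the tower. The limit of the perfections of the levels is a perfectoid space over $C^\flat$. We denote its untilt over $C$ by $\hat Y$. We use the following properties, see \cite[Sections 6 and 7]{Sch12}.

\begin{itemize}
\item The topological space and the \'etale topos of $\hat Y$ are the limits of those of the levels, and $\hat Y(C)=\varprojlim Y'(C^\flat)$. Every finite \'etale cover of $\hat Y$ comes from a level.
\item The sheaf $\Ob=\OO^+/\mathfrak m\OO^+$ does not change under tilting.
\item Let $\mathcal L$ be a locally constant sheaf of finite abelian $\ell$-groups on $Y$. Then $H^*(Y,\mathcal L)=H^*(\hat Y,\mathcal L)^\Delta$. Averaging over $\Delta$ is a projection onto this subgroup, functorial in $\mathcal L$.
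\end{itemize}

A tower can be pulled back along a morphism $Y_1\to Y$, and this gives a morphism $\hat Y_1\to\hat Y$. We can also {\em raise the level}, that is, replace $Y$ with a connected component of a level and keep the part of the tower above it.

\subsection{Convergent sequences}
Let $U$ be a quasi-compact separated rigid space over $C$ and let $X\subset U$ be a closed analytic subspace. By a neighborhood of $X$ we mean a quasi-compact open set containing $X$. The tubes $\{|f_j|\le\epsilon\}$, formed from generators of the ideal of $X$ on a finite affinoid cover, are a basis of neighborhoods. By compactness, a constructible set disjoint from $X$ is disjoint from some tube.

We call a neighborhood $V$ {\em good} if the restriction
\[
H^*(V,\Z/\ell)\to H^*(X,\Z/\ell)
\]
is an isomorphism. The same then holds for any sheaf on $V$ that is an iterated extension of copies of $\Z/\ell$. Huber proved that good neighborhoods exist (\cite[Theorem 3.6]{Hu98}, see also \cite[Theorem 1.1]{Ito}). Applying his theorem inside each tube, we see that they form a basis.

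We fix a non-principal ultrafilter on $\N$. The words ``almost all $n$'' always refer to it, and sequences need only be defined for almost all $n$. Consider smooth projective varieties $Y_n$ over $C^\flat$, towers over them with groups $\Delta_n$, and morphisms
\[
\varphi_n:\hat Y_n\to U .
\]

\begin{definition}
The sequence $\varphi_n$ {\em converges to $X$} if the following holds for every neighborhood $N$ of the diagonally embedded $X\subset U\times U$. For almost all $n$, all the maps $(\varphi_n,\varphi_n\circ\delta)$ with $\delta\in\Delta_n$ take values in $N$.
\end{definition}

For trivial towers this just says that every neighborhood of $X$ contains the image of almost all $\varphi_n$. Convergence is preserved by pull-back along morphisms $Y_n'\to Y_n$. Two sequences over the same $Y_n$, converging to $X$ and to $X'$, combine into a sequence converging to $X\times X'$. Its towers are the fiber products of the given ones.

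\begin{lemma}\label{lem:converge}
\begin{enumerate}
\item Suppose that every neighborhood of $X$ contains the image of almost all $\varphi_n$. Then the sequence converges to $X$ after raising the levels.
\item A sequence converging to $X$ induces ring homomorphisms
\[
\varphi_n^*:H^*(X)\to H^*(Y_n)
\]
for almost all $n$. They are functorial in $Y_n$ and in the pair $(U,X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_n$ be a decreasing basis of neighborhoods of the diagonal of $U$. The space $\hat Y_n$ is quasi-compact and $\Delta_n$ acts on it continuously. Hence $(\varphi_n,\varphi_n\circ\delta)$ takes values in $N_n$ for all $\delta$ in an open subgroup, and we pass to the corresponding level. The sets $N_n\cap(V\times U)$, where $V$ is a neighborhood of $X$, form a basis of neighborhoods of $X$ in $U\times U$. This proves (1).

For (2), take a good neighborhood $V\subset U$ of $X$ and a good neighborhood $N\subset V\times V$ of $X$. The two projections $N\to V$ agree on $X$, so they induce the same map in cohomology. Therefore the image of
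\[
H^*(X,\Z/\ell^r)=H^*(V,\Z/\ell^r)\to H^*(\hat Y_n,\Z/\ell^r)
\]
is $\Delta_n$-invariant for all $r$, as soon as the maps $(\varphi_n,\varphi_n\circ\delta)$ land in $N$. Independence of $V$ and functoriality hold for almost all $n$ because good neighborhoods form a basis.
\end{proof}

\subsection{Approximation and domination}

\begin{definition}
A projective variety $X$ of dimension $d$ over $C$ is {\em approximable} if, for some embedding $X\subset U$ as above, there is a sequence converging to $X$ such that $\varphi_n^*$ is non-zero on $H^{2d}(X)$ for almost all $n$.
\end{definition}

This condition is weaker than those found in the literature, as the next statement shows.

\begin{proposition}\label{prop:ambient}
Let $P$ and $P'$ be projective varieties over $C$ and $C^\flat$. Suppose we are given a tower over $P'$ and a morphism $\pi:\hat P'\to P$ such that $\pi^*H^*(P)$ contains $H^*(P')$. Let $X\subset P$ be a subvariety of dimension $d$ with the following property.
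\begin{itemize}
\item[$(*)$] For every neighborhood $V$ of $X$, some level contains a closed $d$-dimensional subvariety whose preimage in $\hat P'$ lies in $\pi^{-1}(V)$.
\end{itemize}
Then $X$ is approximable.
\end{proposition}

\begin{proof}
Take such subvarieties for a decreasing basis of neighborhoods, and let $Y_n$ be smooth projective alterations of them \cite{dJ}. By Lemma \ref{lem:converge} we get a sequence converging to $X$. The $d$-th power of an ample class of $P'$ is non-zero on $Y_n$. By assumption it comes from $H^{2d}(P)$, and hence from $H^{2d}(X)$.
\end{proof}

\begin{example}\label{ex:toric}
Let $P$ and $P'$ be the smooth projective toric varieties with a given fan, and take the trivial tower. Scholze constructed a morphism $\pi$ which is an isomorphism in cohomology \cite[Theorem 8.5 and Proposition 8.6]{Sch12}. He proved $(*)$ for every set-theoretic complete intersection $X\subset P$ \cite[Corollary 8.8]{Sch12}, and deduced the weight-monodromy conjecture for the smooth ones. The $p$-adic version of this result is in \cite{BKV}. In \cite[Conjecture 2.15]{Sch13} he conjectured that $(*)$ holds for all smooth $X\subset\PP^N$, and observed that this would imply the weight-monodromy conjecture in general.
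\end{example}

\begin{example}\label{ex:abelian}
Let $P$ and $P'$ be abelian varieties such that $\varprojlim_{[p]}P$ tilts to $\varprojlim_{[p]}P'$. The second limit is the perfection of a tower with group $T_pP'(C^\flat)$. Multiplication by $p$ is bijective on $\ell$-adic cohomology, so Proposition \ref{prop:ambient} applies. This is the setting in which Wear \cite{Wear} proved the weight-monodromy conjecture for complete intersections in abelian varieties.
\end{example}

If $X\to Z$ is a surjective morphism of smooth projective varieties, then $H^*(Z)$ is a direct summand of $H^*(X)$. So for the weight-monodromy conjecture one needs much less than Scholze's conjecture. It would be enough to dominate each $Z$ by {\em some} smooth $X$ that satisfies $(*)$ in {\em some} toric or abelian variety. We show that this cannot be done.

\subsection{The surface $S$}
Let $\Gamma\subset\PP^2$ be a smooth quartic over $C$ without hyperflexes, for instance the Klein quartic $x^3y+y^3z+z^3x=0$. Put
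\[
S=\{(x_1,x_2,x_3,x_4)\in\Gamma^4\ :\ x_1+x_2+x_3+x_4\text{ is cut out by a line}\}.
\]
This is a smooth connected surface, see Section \ref{sec:S}. For the Klein quartic it is defined over $\Q$, and so it has good reduction at all but finitely many primes.

\begin{theorem}\label{thm:main}
Let $X\subset U$ be a closed analytic subspace and $f:X\to S$ a morphism. If $\varphi_n$ converges to $X$, then $\varphi_n^*f^*$ vanishes on $H^4(S)$ for almost all $n$.
\end{theorem}

The proof is completed in Section \ref{sec:obstruction}. Assuming the contrary, we recover a curve of genus $3$ over $C^\flat$ from the cohomology ring of $S$. We then show that this curve has too many \'etale $p$-covers.

\begin{corollary}\label{cor:main}
No projective variety with a surjective morphism to $S$ is approximable. The same holds for smooth projective varieties with a dominant rational map to $S$.
\end{corollary}

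\begin{proof}
If $f:X\to S$ is surjective and $L$ is an ample class, then $f^*[\mathrm{pt}]\cdot L^{d-2}$ generates $H^{2d}(X)$. A rational map from a smooth variety to $S$ is a morphism, since $S$ embeds in an abelian variety.
\end{proof}

In particular, $(*)$ fails for every embedding of every such variety in the ambient spaces of Examples \ref{ex:toric} and \ref{ex:abelian}, including $\PP^N$.

\begin{corollary}
Let $S$ be the complex surface attached to the Klein quartic. No irreducible set-theoretic complete intersection in a smooth projective complex toric variety admits a surjective morphism to $S$.
\end{corollary}

\begin{proof}
Choose an isomorphism of fields $\mathbb C\cong\mathbb C_p$, and combine Example \ref{ex:toric} with Corollary \ref{cor:main}.
\end{proof}

\begin{corollary}
Every projective variety $Z$ over $C$ of dimension at least $2$ has an alteration $Z'$ such that no projective variety mapping onto $Z'$ is approximable.
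\end{corollary}

\begin{proof}
The surface $S$ is finite over the dual plane. Choose a dominant rational map from $Z$ to this plane, and take a compositum of $C(Z)$ and $C(S)$ over its function field. Let $Z'$ be a projective model of the compositum that maps to both $Z$ and $S$.
\end{proof}

\begin{remark}
The closest earlier result of this shape that we know is due to van Dobben de Bruyn \cite{vD}. He constructed a variety in characteristic $p$ that is not dominated by any smooth proper variety which lifts to characteristic $0$. The idea of using fibrations over curves to make an obstruction stable under domination is taken from his paper.
\end{remark}

\section{Limits}

In this section $\varphi_n:\hat Y_n\to U$ is a sequence converging to $X$.

\subsection{The limit map}
Let $C^*$ be the ring of bounded sequences in $C$, modulo the sequences that tend to zero along the ultrafilter. It is a complete valued field containing $C$.

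Almost all terms of a sequence $x_n\in U(C)$ lie in one affinoid. Evaluating the functions of this affinoid gives a point $\lim x_n\in U(C^*)$. The construction commutes with morphisms and products. The limit lies in a closed analytic subspace $Z$ if and only if every neighborhood of $Z$ contains almost all $x_n$.

\begin{definition}
The {\em limit map}
\[
\varphi_\infty:\prod_n Y_n(C^\flat)\to X(C^*)
\]
sends $(y_n)$ to $\lim\varphi_n(\hat y_n)$, where $\hat y_n\in\hat Y_n(C)$ is any lift of $y_n$.
\end{definition}

By the definition of convergence, the result does not depend on the lifts.

\begin{lemma}\label{lem:support}
Suppose $\varphi_\infty$ takes values in a closed analytic subspace $Z\subset X$. Then $\varphi_n$ converges to $Z$. In particular, $\varphi_n^*$ factors through $H^*(Z)$ for almost all $n$.
\end{lemma}

\begin{proof}
Let $V$ be a neighborhood of $Z$. For almost all $n$ the set $\varphi_n^{-1}(V)$ contains $\hat Y_n(C)$, since otherwise we could choose points whose limit is outside $Z$. This set is the preimage of a quasi-compact open subset of some level. Such a subset, if it contains all classical points, is the whole level. So $\varphi_n$ takes values in $V$. It remains to note that the sets $N\cap(V\times U)$, with $N$ a neighborhood of $X$ in $U\times U$, form a basis of neighborhoods of $Z$ in $U\times U$.
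\end{proof}

\subsection{Maps of degree zero}
The next statement goes in the opposite direction, from cohomology to points. The use of units modulo principal units to carry line bundles through tilting follows Heuer \cite{He}.

\begin{proposition}\label{prop:constant}
Let $h:X\to\PP^m$ be a morphism and let $T_n\subset Y_n$ be connected Zariski closed subsets. Suppose that $\varphi_n^*h^*c_1(\OO(1))$ has degree zero on every curve in $T_n$. Then $h\circ\varphi_\infty$ is constant on $\prod T_n(C^\flat)$.
\end{proposition}

\begin{proof}
Equip $\PP^m$ with its standard ultrametric distance and fix $\eta\in|C^\times|$ with $\eta<1$. Cover $X$ by finitely many affinoids $U_a\subset U$ such that $h(X\cap U_a)$ lies in a standard polydisc $\{|z_i|\le|z_{j(a)}|\text{ for all }i\}$. Lift the functions $h^*(z_i/z_{j(a)})$ to functions $q_{a,i}$ on $U_a$, with $q_{a,j(a)}=1$. On a small good neighborhood $V\subset\bigcup U_a$ of $X$ we have
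\begin{equation}\label{eq:glue}
|q_{a,i}|\le 1,\qquad |q_{a,i}-q_{a,j(b)}\,q_{b,i}|\le\eta
\end{equation}
wherever these functions are defined.

Thus each $x\in V(C)$ gives a point $q(x)\in\PP^m(C)$, well defined up to distance $\eta$. By convergence, for almost all $n$ the point $q(\varphi_n(\hat y))$ depends, up to distance $\eta$, only on the image of $\hat y$ in $Y_n$. We will show that for such $n$ these points are within $\eta$ of each other over all of $T_n$. Since $\eta$ is arbitrary, this proves the proposition.

Any two points of $T_n$ are joined by a chain of curves, and the distance is ultrametric. So it is enough to treat the normalization $W$ of one curve in $T_n$. Pull back the tower to $W$ and let $\hat W$ be a connected component of its untilt. The space of a rigid curve with its sheaf $\OO^+$ is the limit of its formal models \cite[Theorem 2.22]{Sch12}, and semistable models are cofinal \cite{BL}. Hence the ringed space $(\hat W,\Ob)$ is the perfection of the limit of the special fibers $\mathcal W_k$. Here $\mathcal W$ runs over the semistable models of the connected levels $W'$ under $\hat W$. These fibers are proper, connected and reduced, so
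\begin{equation}\label{eq:const}
H^0(\hat W,\Ob)=k .
\end{equation}

By \eqref{eq:glue} the reductions of the $q_{a,i}$ are generating sections of an invertible $\Ob$-module $\bar L$ on $V$. The Kummer sequences
\[
1\to\mu_{\ell^r}\to\Ob^\times\to\Ob^\times\to1
\]
are exact in the \'etale topology and compatible with tilting. They attach to $\bar L$ a class in $H^2(V)$ whose restriction to $X$ is $h^*c_1(\OO(1))$.

On $\hat W$, for some $s$, the $p^s$-th powers of our sections come from a morphism $\mathcal W_k\to\PP^m_k$. Let $\bar M$ be the pull-back of $\OO(1)$ under this morphism. It lifts to a line bundle on the relative curve $\mathcal W$. Comparing Kummer classes we get
\[
\deg\bar M=p^s\int_{W'}\varphi_n^*h^*c_1(\OO(1))=0 .
\]
So the morphism $\mathcal W_k\to\PP^m_k$ is constant. Therefore there is an index $j$ with $|q_{a,j}|=1$ everywhere on $\hat W$.

Fix $i$. The local functions $u_a=q_{a,i}/q_{a,j}$ on $\hat W$ agree up to $\eta$ on overlaps. Let $c\in C$ be the value of one of them at a point $w\in\hat W(C)$, and let $\rho=\max_a\sup|u_a-c|$. Suppose $\rho>\eta$.

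First we check that $\rho\in|C^\times|$. Rescale the functions $u_a-c$ so that their supremum lies in $(|p|,1]$. Modulo $p$ they are then locally given by $p$-power roots of functions on a level, and the maximum modulus principle applies to these.

So we can choose $\varpi\in C$ with $|\varpi|=\rho$. The functions $(u_a-c)/\varpi$ glue to a non-zero global section of $\Ob$ which vanishes at $w$. This contradicts \eqref{eq:const}. Hence $\rho\le\eta$ for every $i$, as required.
\end{proof}

\section{Fibrations}

In this section $Y$ is a smooth projective surface over an algebraically closed field of characteristic different from $\ell$. A {\em fibration} is a morphism $g:Y\to B$ onto a smooth curve with $g_*\OO_Y=\OO_B$. We regard $H^1(B)$ as a subspace of $H^1(Y)$.

\subsection{Maps to abelian varieties}

\begin{lemma}\label{lem:abelian}
Let $h:Y\to A$ be a non-constant morphism to an abelian variety and let $\theta$ be an ample class on $A$. Suppose that $\gamma\cdot h^*\theta=0$ for a non-zero $\gamma\in H^1(Y)$. Then $h(Y)$ is a curve, and $\gamma\in H^1(B)$, where $Y\to B$ is the Stein factorization of $h$.
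\end{lemma}

\begin{proof}
Let $\sum m_ZZ$ be an effective divisor in a positive multiple of $h^*\theta$, and let $\tilde Z$ be the normalization of $Z$. For all $\gamma'\in H^1(Y)$ we have
\[
\sum m_Z\int_{\tilde Z}\gamma\gamma'=0 .
\]
The left side is the Riemann form of a polarization of $\prod\Pic^0(\tilde Z)$. It is non-degenerate on the rational Tate module of every abelian subvariety, in particular of the image of $\Pic^0(Y)_{\mathrm{red}}$. Hence $\gamma$ vanishes on every $\tilde Z$.

If $h(Y)$ is a surface, then every curve of $Y$ occurs in such a divisor. Taking a smooth ample curve, we contradict the weak Lefschetz theorem. So $h(Y)$ is a curve, and every component $Z$ of a fiber of $Y\to B$ occurs in such a divisor. Let $A_1$ be the quotient of $\Alb(Y)$ by the images of the Jacobians of all these $\tilde Z$. Then $\gamma$ comes from $A_1$. The map $Y\to A_1$ contracts the fibers, so it factors through $B$.
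\end{proof}

\begin{corollary}\label{cor:fiber}
Let $Y\to B$ be a fibration with fiber class $F$, and let $0\ne\alpha\in H^1(B)$. If $\gamma\in H^1(Y)$ satisfies $\gamma F=0$ or $\gamma\alpha=0$, then $\gamma\in H^1(B)$.
\end{corollary}

\begin{proof}
The second condition implies the first, because $F=\alpha\alpha'$ for some $\alpha'\in H^1(B)$. Apply Lemma \ref{lem:abelian} to the map from $Y$ to the Jacobian of $B$.
\end{proof}

\subsection{Liftable classes}
Let $\Lambda=\Z_\ell[[T]]$, with maximal ideal $\mathfrak n$. A class $\alpha\in H^1(Z,\Z_\ell)$ on a space $Z$ defines a local system $\Lambda_\alpha$ with monodromy $(1+T)^\alpha$.

\begin{definition}
A class $\beta\in H^1(Z,\Z_\ell)$ {\em lifts along} $\alpha$ if, for every $r$, its reduction lies in the image of the map $H^1(Z,\Lambda_\alpha/\mathfrak n^r)\to H^1(Z,\Z/\ell^r)$ given by $T\mapsto0$.
\end{definition}

\begin{example}\label{ex:lift}
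The pro-$\ell$ fundamental group of $\Gamma$ maps onto a free pro-$\ell$ group on two generators. Let $\alpha,\beta\in H^1(\Gamma,\Z_\ell)$ be dual to these generators. Then $\alpha\beta=0$. Moreover $\beta$ lifts along $\alpha$, because a cocycle on a free group can be prescribed arbitrarily on the generators.
\end{example}

\begin{lemma}\label{lem:lift}
Let $\varphi_n$ converge to $X$. If $\beta$ lifts along $\alpha$ on $X$, then $\varphi_n^*\beta$ lifts along $\varphi_n^*\alpha$ on $Y_n$ for almost all $n$.
\end{lemma}

\begin{proof}
Both classes extend to a good neighborhood $V$. The sheaf $\Lambda_\alpha/\mathfrak n^r$ is an iterated extension of copies of $\Z/\ell$, so the lift of $\beta$ extends to $V$ as well. Pull it back to $\hat Y_n$ and average over $\Delta_n$.
\end{proof}

\begin{proposition}\label{prop:cdf}
Let $\alpha,\beta\in H^1(Y,\Z_\ell)$ be linearly independent, and suppose $\beta$ lifts along $\alpha$. Then some connected finite \'etale cover $Y'\to Y$ has a fibration $Y'\to B$ with $\alpha\in H^1(B)$.
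\end{proposition}

\begin{proof}
Let $\Omega$ be the pro-$\ell$ fundamental group of $Y$. It is topologically finitely generated. By compactness there is a continuous cocycle $c:\Omega\to\Lambda_\alpha$ with $c\equiv\beta$ modulo $T$. Choose $x\in\Omega$ with $\alpha(x)=0$ and $\beta(x)\ne0$. Then $c(x)$ is a non-zero power series.

Let $M$ be a continuous $\Lambda$-module of finite dimension over $\Q_\ell$. Cocycles $\Omega\to M$ are determined by their values on generators. These values are subject to $\Lambda$-linear equations which do not depend on $M$. So the cocycles form the group $\Hom_\Lambda(I,M)$ for a fixed finitely generated $\Lambda$-module $I$. Choose $0\ne e\in\Lambda$ such that $I[1/e]$ is free.

A non-zero element of $\Lambda$ has finitely many zeros in the open unit disc. So we can take $r$ such that $\alpha\not\equiv0$ modulo $\ell^r$, and such that $e\cdot c(x)$ does not vanish at $T=\zeta-1$ for any primitive $\ell^r$-th root of unity $\zeta$. Put $E=\Q_\ell(\zeta)$, and let $E_\zeta$ be the local system with monodromy $\zeta^\alpha$. Then
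\begin{equation}\label{eq:twisted}
H^1(Y,E_\zeta)\ne0,\qquad\alpha\cdot H^1(Y,E_\zeta)=0 .
\end{equation}
Indeed, the specialization of $c$ is non-zero at $x$, while all coboundaries vanish there. Further, since $I[1/e]$ is free, every cocycle with values in $E_\zeta$ lifts to $E[\epsilon]/\epsilon^2$, where $1+T$ acts by $\zeta(1+\epsilon)$. The obstruction to such a lift is the cup product with $\alpha$.

Let $Y'\to Y$ be the connected cyclic cover defined by $\alpha$ modulo $\ell^r$, and let $\tau$ be a deck transformation of order $\ell$. The faithful characters of the deck group are the characters $\zeta^\alpha$ above. So $(\tau^*-1)H^1(Y')\otimes E$ is a sum of groups \eqref{eq:twisted}. Consider
\[
h:Y'\to\Alb(Y'),\qquad h(y)=[\tau y]-[y].
\]
The image of $h^*$ in degree one is $(\tau^*-1)H^1(Y')$. Hence $h$ is non-constant, and $\alpha\cdot h^*\theta=0$ for an ample class $\theta$. Lemma \ref{lem:abelian} completes the proof.
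\end{proof}

\begin{remark}
Proposition \ref{prop:cdf} is an $\ell$-adic form of the theorems of Castelnuovo--de Franchis and Siu--Beauville, see \cite{Cat} and its appendix. The vanishing in \eqref{eq:twisted} is the first order deformation argument of Green and Lazarsfeld \cite{GL}.
\end{remark}

\section{Collinear quadruples}\label{sec:S}

\subsection{The cohomology of $S$}
The surface $S$ is the fiber of $\Gamma^4\to\Pic^4(\Gamma)$ over the canonical class. It is finite and flat over the dual plane. At any point of $S$ the $x_i$ lie on a line and are not all equal. So the differential of $\Gamma^4\to\Pic^4(\Gamma)$ has rank $2$ there, and $S$ is smooth.

For $i\ne j$ the projection $(x_i,x_j):S\to\Gamma^2$ is the quotient by the involution exchanging the other two points. This involution has fixed points, so $S$ is connected.

For $\xi\in H^1(\Gamma)$ we write $\xi_i\in H^1(S)$ for its pull-back under the $i$-th projection, and $V_i$ for the space of all $\xi_i$. Let $D_i$ be the pull-back of the class of a point. We put
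\[
H=D_1+D_2+D_3+D_4,\qquad a(\xi)=\xi_3-\xi_4 .
\]

\begin{lemma}\label{lem:S}
\begin{enumerate}
\item The kernel of $\bigoplus V_i\to H^1(S)$ consists of the quadruples $(\xi_1,\xi_2,\xi_3,\xi_4)$ with $\xi\in H^1(\Gamma)$.
\item For $i\ne j$ we have $H\in3D_i+3D_j+V_iV_j$.
\item The products $a(\xi)a(\xi')$ lie in the subring generated by $V_1$ and $V_2$. They span a space of dimension greater than one.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sum\xi_i=0$, since $\sum x_i$ is constant in $\Pic^4(\Gamma)$. Subtracting such a relation, we may assume that a given relation has no term in $V_4$. Then its term in $V_3$ is invariant under the exchange of $x_3$ and $x_4$. So this term is zero, and then so are the other two. This proves (1).

The class $H$ is symmetric, so it comes from $\Gamma^2$ under $(x_i,x_j)$. Its coefficients at $D_i$ and $D_j$ are determined by $D_iD_j=2$ and $HD_i=HD_j=6$. This proves (2).

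The products in (3) are invariant under the exchange of $x_3$ and $x_4$, so they come from $\Gamma^2$ under $(x_1,x_2)$. The component of $a(\xi)a(\xi')$ in $V_3\otimes V_4$ is $\xi'\otimes\xi-\xi\otimes\xi'$, so they span a copy of $\Lambda^2H^1(\Gamma)$.
\end{proof}

\subsection{Abelian relations}
Let $Y$ be a surface as in Section 3.

\begin{definition}
A {\em quartic structure} on $Y$ consists of a homomorphism of graded rings $H^*(S)\to H^*(Y)$ that is injective in degrees at most $2$, together with fibrations $g_i:Y\to B_i$, $i=1,\dots,4$, such that $V_i$ maps into $H^1(B_i)$.
\end{definition}

We keep the notations $\xi_i$, $V_i$, $D_i$, $H$ for the images in $H^*(Y)$. Each $D_i$ is a product of two elements of $V_i$, so it is a non-zero multiple of the fiber class of $g_i$. Since $D_i$ and $D_j$ are linearly independent for $i\ne j$, the four fibrations are distinct and $D_iD_j\ne0$ on $Y$.

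\begin{proposition}\label{prop:relations}
If $b_i\in H^1(B_i)$ and $b_1+b_2+b_3+b_4=0$, then $b_i\in V_i$ for all $i$.
\end{proposition}

\begin{proof}
Let $\eta\in H^1(B_i)$ be orthogonal to $V_i$, and let $j\ne i$. We have $\eta V_i=0$, $\eta D_i=0$ and $b_jD_j=0$. By Lemma \ref{lem:S}(2) it follows that $\eta b_jH=0$. The relation then gives $\eta b_iH=0$. But $\eta b_i$ is a multiple of $D_i$, and $D_iH=3D_iD_j\ne0$. Hence $\eta b_i=0$. So $b_i$ lies in the double orthogonal of $V_i$ in $H^1(B_i)$, which is $V_i$.
\end{proof}

\begin{corollary}\label{cor:A}
There are an abelian variety $A$, an isomorphism $H^1(A)\cong H^1(\Gamma)$ and morphisms $\lambda_i:Y\to A$ such that $\lambda_i^*\xi=\xi_i$.
\end{corollary}

\begin{proof}
Let $A$ be the cokernel of $\Alb(Y)\to\prod\Alb(B_i)$. Then $H^1(A)$ is the kernel of $\bigoplus H^1(B_i)\to H^1(Y)$. By Proposition \ref{prop:relations} and Lemma \ref{lem:S}(1) this kernel is $H^1(\Gamma)$. We take for $\lambda_i$ the composition $Y\to B_i\to\Alb(B_i)\to A$.
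\end{proof}

\subsection{A curve of genus three}

\begin{theorem}\label{thm:genus}
Let $Y$ have a quartic structure, and let a finite group $G$ act on $Y$ so that
\begin{equation}\label{eq:invariants}
V_1+V_2\subset H^1(Y)^G\subset H^1(B_1)+H^1(B_2).
\end{equation}
Let $G_0\subset G$ be the subgroup acting trivially on $V_3$. Then $G_0$ acts on $B_3$, and $B_3/G_0$ has genus $3$.
\end{theorem}

\begin{proof}
Take $\sigma\in G$ and put $u=a+\sigma^*a$ and $v=a-\sigma^*a$. These are linear maps from $H^1(\Gamma)$ to $H^1(Y)$. By Lemma \ref{lem:S}(3) the products $a(\xi)a(\xi')$ are fixed by $\sigma$. This is equivalent to
\[
u(\xi)v(\xi')=u(\xi')v(\xi).
\]
So the product $u(\xi)u(\xi')v(\xi'')$ is antisymmetric in its first two arguments and symmetric in its last two. Such a trilinear map is zero.

By Corollary \ref{cor:A} we have $u=h^*$ for the morphism
\[
h=(\lambda_3-\lambda_4)+(\lambda_3-\lambda_4)\circ\sigma:Y\to A .
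\]
Thus $v(\xi)\cdot h^*\theta=0$ for all $\xi$, where $\theta$ is an ample class on $A$. Suppose that $u$ and $v$ are both non-zero. By Lemma \ref{lem:abelian} all $u(\xi)$ and $v(\xi)$ come from one curve. Then so do all $a(\xi)$, and their products span at most a line. This contradicts Lemma \ref{lem:S}(3). Hence $\sigma^*a=\pm a$.

The class $\xi_3+\xi_4=-\xi_1-\xi_2$ is invariant. So $\sigma$ either lies in $G_0$, or exchanges $\xi_3$ and $\xi_4$ for all $\xi$. In the first case it preserves the fiber class of $g_3$, and hence acts on $B_3$. In the second case it exchanges the fibrations $g_3$ and $g_4$.

Now let $b\in H^1(B_3)^{G_0}$. The invariant class $\sum_{\sigma\in G}\sigma^*b$ has the form $|G_0|\,b+b_4$ with $b_4\in H^1(B_4)$. By \eqref{eq:invariants} and Proposition \ref{prop:relations} we get $b\in V_3$. Thus $H^1(B_3/G_0)=V_3$ has dimension $6$.
\end{proof}

\begin{remark}
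The four fibrations of $S$ form the web behind Lie's theorem on double translation surfaces, see \cite{PP}. Proposition \ref{prop:relations} plays the role of the classical bound on the rank of a $4$-web. The classical proofs differentiate the relations. Working with cup products avoids all questions of separability.
\end{remark}

\section{The obstruction}\label{sec:obstruction}

We now prove Theorem \ref{thm:main}. Suppose that $\varphi_n^*f^*$ is non-zero on $H^4(S)$ for almost all $n$. By Poincar\'e duality on $S$ it is then injective on $H^*(S)$. We replace $Y_n$ with a smooth surface cut out by hyperplanes. By the weak Lefschetz theorem $\varphi_n^*f^*$ stays injective in degrees at most $2$. This property also survives any alteration of $Y_n$. Let $f_i:X\to\Gamma$ be the four components of $f$.

\subsection{Three covers}
Let $\tilde\Gamma\to\Gamma$ be the connected \'etale cover with group
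\[
\Pi=H_1(\Gamma,\Z/p)\cong(\Z/p)^6 .
\]
It has genus $2p^6+1$. Its pull-back under $f_3$ is a $\Pi$-torsor over $X$. The group $H^1(X,\Pi)$ is the direct limit of the groups $H^1(V,\Pi)$ over the neighborhoods $V$ of $X$ \cite[Sections 2.3 and 2.4]{Hu96}. So the torsor extends to some $V$, and its pull-back to $\hat Y_n$ comes from a level.

We replace $U$ and $X$ with the total spaces of the torsors over $V$ and $X$, and $Y_n$ with a component of the torsor over that level. After applying Lemma \ref{lem:converge}(1), we may thus assume that $f_3$ lifts to a morphism
\[
\tilde f:X\to\tilde\Gamma .
\]

The second cover produces the fibrations. Let $\alpha,\beta$ be the classes of Example \ref{ex:lift}. By Lemma \ref{lem:lift} and Proposition \ref{prop:cdf}, some \'etale cover $Y_n^0\to Y_n$ has fibrations $g_i^0:Y_n^0\to B_i^0$ with $\alpha_i\in H^1(B_i^0)$ for $i=1,\dots,4$. (We omit the index $n$ from curves and groups.) Corollary \ref{cor:fiber} shows first that $\beta_i\in H^1(B_i^0)$. It then shows that $V_i\subset H^1(B_i^0)$, since $H^1(\Gamma)=\alpha^\perp+\beta^\perp$. So $Y_n^0$ has a quartic structure.

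The third cover is a Galois closure. Let $L$ be the normal closure of the function field of $Y_n^0$ over that of $B_1^0\times B_2^0$, and let $G$ be its automorphism group over the latter field. From now on $Y_n$ denotes a smooth projective model of $L$ on which $G$ acts and which maps to $Y_n^0$. To get one, take the join of all conjugates of a model over $Y_n^0$. Then alternately normalize and blow up the singular points \cite{Lip}. We pull back $\varphi_n$ to this surface. The Stein factorizations $g_i:Y_n\to B_i$ of the maps to $B_i^0$ give it a quartic structure.

Let $O\subset B_1^0\times B_2^0$ be the open set over which $Y_n$ is finite, and let $O'\subset Y_n$ be its preimage. The complement of $O$ is finite, and $O'/G\to O$ is a universal homeomorphism. Since $H^1(Y_n)$ injects into $H^1(O')$, we obtain
\[
H^1(Y_n)^G=H^1(O)=H^1(B_1^0)\oplus H^1(B_2^0).
\]
So Theorem \ref{thm:genus} applies, and $B_3/G_0$ has genus $3$.

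\subsection{Deck transformations}
The map $\varphi_n^*\tilde f^*$ sends the class of a point of $\tilde\Gamma$ to a non-zero multiple of $D_3$. Hence it is injective on $H^1(\tilde\Gamma)$, and its image $\tilde V$ is annihilated by $D_3$. By Corollary \ref{cor:fiber} we have $\tilde V\subset H^1(B_3)$.

\begin{proposition}\label{prop:deck}
For almost all $n$, every $\sigma\in G_0$ preserves $\tilde V\cong H^1(\tilde\Gamma)$ and acts on it as an element of $\Pi$. If $\sigma$ has a fixed point on $B_3$, then it acts trivially on $\tilde V$.
\end{proposition}

\begin{proof}
If the statement failed, we could choose an offending element for almost all $n$. So it is enough to consider a single sequence $\sigma=(\sigma_n)$ with $\sigma_n\in G_0$. The sequence $\varphi_n$ and its pull-back along $\sigma_n$ combine into a sequence $\Phi_n$ converging to $X\times X$. For $y\in\prod Y_n(C^\flat)$ we write
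\[
\Phi_\infty(y)=(x,x'),\qquad x=\varphi_\infty(y),\quad x'=\varphi_\infty(\sigma y).
\]

For $i=1,2$ the images of $y_n$ and $\sigma_ny_n$ in $Y_n^0$ lie in one fiber of $g_i^0$. This fiber is connected, and $D_i$ has degree zero on its components. Proposition \ref{prop:constant} gives $f_1(x')=f_1(x)$ and $f_2(x')=f_2(x)$. A divisor of degree two on $\Gamma$ lies on a unique line, so
\begin{equation}\label{eq:alternative}
f_3(x')\in\{f_3(x),f_4(x)\}.
\end{equation}

Consider the morphism from $X\times X$ to the Jacobian of $\Gamma$ given by $h(x,x')=[f_3(x')]-[f_3(x)]$. Since $\sigma_n^*\xi_3=\xi_3$, the map $\Phi_n^*h^*$ is zero in degree one. Therefore it is zero on ample classes. By Proposition \ref{prop:constant} the map $h\circ\Phi_\infty$ is constant.

If this constant is non-zero, then \eqref{eq:alternative} gives $f_3(x')=f_4(x)$ for all $y$. By Lemma \ref{lem:support} this implies $\sigma_n^*\xi_3=\xi_4$ for almost all $n$, which is false. Hence $f_3(x')=f_3(x)$ for all $y$. By Lemma \ref{lem:support} again, $\Phi_n$ converges to
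\[
X\times_\Gamma X=\bigsqcup_{\gamma\in\Pi}Z_\gamma,\qquad Z_\gamma=\{\tilde f(x')=\gamma\tilde f(x)\}.
\]
Apply Proposition \ref{prop:constant} to a locally constant map to $\PP^1$ that separates the $Z_\gamma$. It shows that $\Phi_\infty$ takes values in a single $Z_\gamma$. By Lemma \ref{lem:support}, for almost all $n$ the element $\sigma_n$ acts on $\tilde V$ as $\gamma$.

Finally, suppose that $\sigma_n$ fixes a point of $B_3$ for almost all $n$, and choose $y_n$ in the fiber of $g_3$ over this point. Then $\sigma_ny_n$ lies in the same fiber. Proposition \ref{prop:constant}, applied to $\tilde f$ and these fibers, gives $\tilde f(x')=\tilde f(x)$. Since $\Pi$ acts freely on $\tilde\Gamma$, we get $\gamma=1$.
\end{proof}

\subsection{The $p$-rank}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an index $n$ for which all of the above holds. Let $G_1\subset G_0$ be the kernel of the action on $\tilde V$. By Proposition \ref{prop:deck} the quotient $G_0/G_1$ is an elementary abelian $p$-group, and $G_1$ contains the stabilizer of every point of $B_3$. So $G_0/G_1$ acts freely on $B_3/G_1$, and
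\[
B_3/G_1\to B_3/G_0
\]
is a connected \'etale Galois cover with this group.

The base is a curve of genus $3$ in characteristic $p$, so its $p$-rank is at most $3$. Hence the cover has degree at most $p^3$, and the genus of $B_3/G_1$ is at most $2p^3+1$. On the other hand, $H^1(B_3/G_1)=H^1(B_3)^{G_1}$ contains $\tilde V$. So this genus is at least $2p^6+1$, a contradiction.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} is not evidence against the weight-monodromy conjecture, which holds for all surfaces by \cite{RZ} and \cite{dJ}. The proof uses the ring structure of $H^*(S)$ and the \'etale covers of $S$. It does not exclude transferring the groups $H^i(X)$ to characteristic $p$ one at a time by algebraic correspondences.
\end{remark}

\end{document}
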